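\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
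\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}

\title[Optimal Limit Multiplicity for Unitary Groups]{Optimal Limit Multiplicity for Unitary Groups at Arbitrary Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the multiplicity of every cohomological representation of a unitary group at every principal congruence level, including levels divisible by inert, ramified and small primes. For groups defined by Hermitian forms we show that the exponent is optimal. The Sarnak--Xue conjecture follows for all these representations and levels. The main new ingredient is a uniform bound for the fixed vectors in Arthur packets of $p$-adic unitary groups. We use Mok's classification for quasisplit groups, but not the non-generic part of the classification for inner forms.
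\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $E/F$ be a CM extension of number fields and let $G/F$ be an inner form of the quasisplit unitary group $U(N)=U_{E/F}(N)$. Fix a faithful representation of $G$. Each nonzero ideal $\fn\subset\mO_F$, of norm $|\fn|$, then defines a principal congruence subgroup $K(\fn)\subset G(\BA_f)$ and a lattice $\Gamma(\fn)=G(F)\cap K(\fn)$ in $G_\infty=\prod_{v\mid\infty}U(a_v,b_v)$. For an irreducible unitary representation $\pi$ of $G_\infty$, let $m(\pi,\fn)$ be its multiplicity in $L^2_{\rm disc}(\Gamma(\fn)\backslash G_\infty)$.

This article is concerned with the growth of $m(\pi,\fn)$ when $\pi$ is \emph{cohomological}, meaning that it has $(\fg,K)$-cohomology with some finite-dimensional coefficients. In the cocompact case these multiplicities determine the Betti numbers of $\Gamma(\fn)$, by Matsushima's formula. The benchmark for the problem is the following prediction of \cite{SX}, in which $p(\pi)$ is the infimum of the $p\geq2$ such that the $K$-finite matrix coefficients of $\pi$ lie in $L^p$.

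\begin{conjecture}[Sarnak--Xue]\label{conj}
One has $m(\pi,\fn)\ll_\eps[\Gamma(1):\Gamma(\fn)]^{2/p(\pi)+\eps}$.
\end{conjecture}

Endoscopy was brought to bear on this problem by Marshall \cite{Ma} for $U(2,1)$, and by Marshall--Shin \cite{MS} for $U(N-1,1)$ at levels whose prime factors split in $E$. Gerbelli-Gauthier \cite{GG} proved that $m(\pi,\fp^n)\ll|\fp^n|^{N(N-2k)}$ for a large unramified prime $\fp$, provided that $\pi$ lies in a single Arthur packet and that its Arthur $SL_2$ is $\nu(2k)\oplus\nu(1)^{N-2k}$. Here $\nu(d)$ is the irreducible representation of dimension $d$.

The strongest general results known to us are those of Dalal and Gerbelli-Gauthier \cite{DGG}, and they concern split levels. They bound $m(\pi,\fn)$ for all cohomological $\pi$, prove Conjecture \ref{conj} when $G_\infty$ has no factor $U(2,2)$, and find exact asymptotics for a special class of $\pi$ when $E/F$ is unramified. They also conjecture the optimal exponent, which is in general smaller than the one they obtain. The local estimate for $GL_N$ that this conjecture calls for was later proved by Dalal, Gerbelli-Gauthier and Marshall \cite{DGM}.

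\subsection{Main Theorem}
Let $\lambda=(\lambda_i)$ be a partition of $N$ with $m_d$ parts equal to $d$. Put
\[
D(\lambda)=\frac12\Big(N^2-\sum_i\lambda_i^2\Big),\qquad r(\lambda)=D(\lambda)+\sum_d\frac{m_d(m_d+1)}2-1 .
\]
We call $\lambda$ a \emph{type} of a cohomological representation $\pi=\otimes_{v\mid\infty}\pi_v$ if every $\pi_v$ lies in an Adams--Johnson packet with Arthur $SL_2$ equal to $\oplus_i\nu(\lambda_i)$. Equivalently, every $\pi_v$ is a Vogan--Zuckerman module attached to a Levi subgroup $\prod U(a_i,b_i)$ for which the $a_i+b_i$ are the parts of $\lambda$. Let $r(\pi)$ be the maximum of $r(\lambda)$ over the types of $\pi$. If $\pi$ has no type then $m(\pi,\fn)=0$ by Section \ref{s:tf}, and we exclude this case.

\begin{theorem}\label{main}
Let $G$ be any inner form of $U(N)$ and let $\pi$ be a cohomological representation of $G_\infty$.
\begin{itemize}
\item[(i)] For all nonzero ideals $\fn$, we have $m(\pi,\fn)\ll_\eps|\fn|^{r(\pi)+\eps}$.
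\item[(ii)] Suppose that $G$ is defined by a Hermitian form and that $G_\infty$ is not compact. There is an ideal $\fn_0$ such that $m(\pi,\fn_0\fn)\gg_\eps|\fn|^{r(\pi)-\eps}$ for all $\fn$ of large norm whose prime factors split in $E$ and do not divide $\fn_0$.
\end{itemize}
\end{theorem}

Thus $r(\pi)$ is the optimal exponent. The corresponding exponent for the adelic quotient is $r(\lambda)+1$, which is the value conjectured in \cite{DGG}.\footnote{In their notation it equals $\frac12(N^2-\sum T_i^2d_i^2)+\sum\big(T_i^2+\frac12T_i(T_i-1)(d_i^2-1)\big)$, with $T_i=m_{d_i}$. The first sum is printed with $d_i$ for $d_i^2$ in their introduction; the case of characters shows that the square is needed.} If the only type of $\pi$ is $(2k,1^{N-2k})$, then $r(\pi)=N(N-2k)$. In that case we also remove the $\eps$ in every tower $\fp^n$ (Proposition \ref{noeps}), which recovers the theorem of \cite{GG} with no condition on $\fp$. We do not remove the $\eps$ in general, and we prove the lower bound only along the levels in (ii).

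\begin{corollary}\label{corSX}
Conjecture \ref{conj} holds, as $\fn$ runs over all nonzero ideals, for every cohomological representation of every inner form of $U(N)$.
\end{corollary}

\begin{corollary}\label{corball}
Suppose that $F\neq\BQ$ and that $G_\infty$ is the product of $U(N-1,1)$ and compact factors. For $i<N-1$ and all $\fn$, we have $\dim H^i(\Gamma(\fn),\BC)\ll_\eps|\fn|^{Ni+\eps}$. If $G$ is defined by a Hermitian form, the exponent $Ni$ is optimal.
\end{corollary}

The last assertion was conjectured in \cite{MS}, and was proved in \cite{DGG} in every other degree for certain lattices.

The main technical result is local. For a local Arthur parameter $\psi$ of $U(N)$ at a finite place $v$, put
\[
\dim_n(\psi)=\sum_{\pi\in\Pi_\psi}\dim\pi^{K_n},
\]
where $K_n$ is the $n$-th congruence subgroup. We say that $\psi$ has type $\lambda$ if its Arthur $SL_2$ is $\oplus_i\nu(\lambda_i)$.

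\begin{theorem}\label{local}
For $\eps>0$ there are constants $C_{v,\eps}$, equal to $1$ for almost all $v$, such that $\dim_n(\psi)\leq C_{v,\eps}\,q_v^{n(D(\lambda)+\eps)}$ for all $n\geq1$ and all $\psi$ of type $\lambda$.
\end{theorem}

The point is the uniformity in $\psi$, whose depth may be as large as $n-1$. At split places this is the theorem of \cite{DGM}.

\subsubsection{Outline of the Proof}
\begin{enumerate}
\item[(i)] (\S\ref{s:prelim}) A local form of the dominant endoscopic group of \cite{GG} reduces Theorem \ref{local} to partitions whose parts have the same parity.
\item[(ii)] (\S\ref{s:bc}) After a bounded number of cyclic base changes, the packet becomes a constituent of a degenerate principal series. Multiplicities of suitable characters of compact subgroups can only increase along the way. This locates the Fourier transform of the character of the packet, and bounds it at the smallest scale.
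\item[(iii)] (\S\ref{s:fixed}) At a fixed place, a rescaling argument propagates this bound to all scales.
\item[(iv)] (\S\ref{s:zero} and \S\ref{s:large}) At a large inert place, we show that $\dim_n(\psi)$ is at most $C^n$ times the square root of the corresponding dimension for $GL_N(E_v)$.
\item[(v)] (\S\ref{s:global}) Whittaker vectors show that there are at most $|\fn|^{T(T+1)/2+\eps}$ relevant cuspidal parameters of rank $T$, which gives the upper bound. For the lower bound we choose test functions with no proper endoscopic transfer.
\end{enumerate}

The local analysis borrows several ideas. The compact subgroups in (ii) are modelled on those of Howe and Yu \cite{Yu}, and the comparison is in the spirit of Kottwitz's base change for units \cite{Ko}. The two moves used in (iv) are those of the homogeneity arguments of Waldspurger and DeBacker \cite{DeB1} and of Kim--Murnaghan \cite{KM}.

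\subsection{Conditionality}
We use Arthur's stabilization of the trace formula and Mok's theorems \cite{Mok} as they are stated. The inputs to these results that were long unavailable are the subject of \cite{AGIKMS} and of the recent preprint \cite{HD}. Unlike \cite{MS,GG,DGG}, we do not assume the classification for non-generic parameters of inner forms announced in \cite{KMSW}.

\section{Parameters, Packets, and the Trace Formula}\label{s:prelim}

\subsection{Notation}
Fix a conjugate self-dual Hecke character $\chi_-$ of $E$ extending the quadratic character of $E/F$. It enters the embeddings of the endoscopic groups $H=U(N_1)\times U(N_2)$, and we suppress the resulting twists of parameters. A finite place $v$ is \emph{good} if $E/\BQ$ and $\chi_-$ are unramified at $v$, the integral model of $G$ is reductive at $v$, and the residue characteristic $p$ exceeds a sufficiently large constant depending on $N$ and $F$.

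We write $\varpi$ for a uniformizer of $F_v$ and $q=q_v$, and normalize absolute values on all extensions of $F_v$ by $|\varpi|=q^{-1}$. On a quasisplit group, $K_n$ is the Moy--Prasad subgroup of depth $n$ at a fixed special vertex, hyperspecial if $v$ is good. Let $\bar1_K$ be the indicator function of $K$ divided by its volume.

Unless we say otherwise, local implied constants are uniform over the good places. The letter $c$ denotes a nonnegative integer, not always the same, which depends on $v$ and \emph{is zero at good places}. A bounded factor at each prime dividing $\fn$ contributes $O_\eps(|\fn|^\eps)$ in total.

\subsection{Local Packets}
Local Arthur parameters are bounded on the Weil group. To such a parameter $\psi$ of $U(N)$, Mok \cite[Theorem 3.2.1]{Mok} attaches a finite multiset $\Pi_\psi$ of unitary representations and a stable distribution $f\mapsto f(\psi)$. The latter transfers to the twisted character of the representation $\pi_\psi$ of $GL_N(E_v)$. If $(H,\psi^H)$ corresponds to $(\psi,s)$, then
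\begin{equation}\label{ecr}
f^H(\psi^H)=\sum_{\pi\in\Pi_\psi}\ip{s_\psi s}{\pi}\tr\pi(f),\qquad s_\psi=\psi(1,-I).
\end{equation}
Call $\psi$ \emph{pure} if the parts of its type all have the same parity. Then $s_\psi$ is central, and $f(\psi)$ is the character of $\oplus_{\pi\in\Pi_\psi}\pi$. A tempered packet has a generic member for each Whittaker datum \cite[\S9.2]{Mok}.

\begin{lemma}\label{transfer}
Let $H=U(N_1)\times U(N_2)$ be an endoscopic group of $G_v$ or of $U(N)_v$. The function $\bar1_{K_n}$ has a transfer which is bi-invariant under $K^H_{n+c}$ and has $L^1$-norm $\ll q^{nN_1N_2}$.
\end{lemma}

\begin{proof}
At good places, $\pm q^{-nN_1N_2}1_{K_n^H}$ is a transfer of $1_{K_n}$ by Ferrari \cite[Theorem 3.2.3]{Fe}, and $\dim G-\dim H=2N_1N_2$.

At any other place we may take $n$ large, so that $K_n=\exp(\varpi^n\fg_0)$ for a fixed lattice $\fg_0$. Near the identity, the transfer factors satisfy $\Delta(\exp t^2Y,\exp t^2X)=|t|^{2N_1N_2}\Delta(\exp Y,\exp X)$; see \cite[\S2.3]{Wa}. Choose a transfer $f^H$ of $1_{K_{n_0}}$ for one large $n_0$ of each parity, and cut it off to a small stably invariant open and closed neighbourhood of $1$. Then $\exp Y\mapsto q^{-2aN_1N_2}f^H(\exp\varpi^{-2a}Y)$ is a transfer of $1_{K_{n_0+2a}}$, and the lemma follows.
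\end{proof}

Write $\psi=\psi_+\oplus\psi_-$ according to the parity of the parts, with dimensions $N_\pm$ and types $\lambda_\pm$. As in \cite[\S3.2]{GG}, taking $s=s_\psi$ removes all the signs in \eqref{ecr}. Hence
\begin{equation}\label{pure}
\dim_n(\psi)\ll q^{nN_+N_-}\dim_{n+c}(\psi_+)\dim_{n+c}(\psi_-).
\end{equation}
Note that $D(\lambda)=N_+N_-+D(\lambda_+)+D(\lambda_-)$.

\begin{theorem}[{\cite[\S3]{DGM}}]\label{GLbound}
Let $\psi$ be an Arthur parameter of type $\lambda$ for $GL_N$ over a $p$-adic field with residue field of size $Q$. Then $\dim\pi_\psi^{K_n}\leq C_{N,\eps}\,Q^{n(D(\lambda)+\eps)}$.
\end{theorem}

The constant does not depend on the field. Indeed, this is so for the three estimates in \cite[\S3]{DGM} from which the theorem is assembled: those for supercuspidal representations, for Speh representations and for parabolic induction.

\subsection{The Trace Formula}\label{s:tf}
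Fix the infinitesimal character of a finite-dimensional representation of $G_\infty$. By regularity and Clozel's purity lemma, a global parameter of $U(N)$ with this infinitesimal character is square-integrable. It has the form $\psi=\boxplus_i\tau_i\boxtimes\nu(d_i)$, where each $\tau_i$ is, up to a twist by $\chi_-$, a cuspidal parameter of some $U(T_i)$ which is discrete at infinity. There are finitely many possibilities for the $T_i$, the $d_i$ and the $\tau_{i,\infty}$. All the $\tau_{i,v}$ are tempered \cite{Ca}.

The part of $L^2_{\rm disc}(G(F)\backslash G(\BA))$ with this infinitesimal character is a direct sum of subspaces $L^2_\psi$, and for factorizable $f$ we have
\begin{equation}\label{stf}
\tr(f\mid L^2_\psi)=\sum_{(H,\psi^H)}C(\psi,H)\prod_vf_v^H(\psi_v^H).
\end{equation}
The sum is over the ways of dividing the summands of $\psi$ into two sets, $\psi^H=\psi_1\times\psi_2$, and $2^{-N-1}\leq|C(\psi,H)|\leq1$. This combines the stabilization \cite[\S3.3]{KMSW}, the stable multiplicity formula \cite[Theorem 5.1.2]{Mok} and \cite[Theorem 6.2]{BC}; see \cite[\S3.1]{GG}. Only packets of quasisplit groups appear in it.

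At an archimedean place, Mok's distributions are those of Adams--Johnson \cite{AMR}. By the character identities of \cite{AJ}, the term $f_v^H(\psi_v^H)$ is therefore a linear combination of the traces of the members of the Adams--Johnson packet of $\psi_v$ on $G_v$, with coefficients of modulus $1$.

\section{Upper Bounds from Base Change}\label{s:bc}

In this section and the next, $v$ is a non-split finite place, $k_0=F_v$, $k_1=E_v$, and $G$ is the quasisplit group $U(N)$ over $k_0$. The parameter $\psi$ is pure of type $\lambda$, and $D=D(\lambda)$. We work in two regimes at once.
\begin{itemize}
\item[-] In the \emph{fixed regime}, $v$ is arbitrary and constants may depend on $v$.
\item[-] In the \emph{uniform regime}, $v$ is good and constants depend only on $N$.
\end{itemize}
Constants never depend on $\psi$.

\subsection{A Tower of Base Changes}
By Jordan's theorem there is $J\geq N!$ such that every finite subgroup of $GL_N(\BC)$ has an abelian subgroup of index at most $J$. Let $k'$ be the compositum of the extensions of $k_1$ of degree at most $J$. It is finite and Galois over $k_0$. In the uniform regime its degree is bounded and prime to $p$. Choose a tower $k_0\subset k_1\subset k_2\subset\dots\subset k'$ of cyclic extensions of prime degree. Objects attached to the top field will carry a prime.

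Let $\Pi_0=\oplus_{\pi\in\Pi_\psi}\pi$. For $i\geq1$, let $\Pi_i$ be the base change of $\pi_\psi$ to $G(k_i)=GL_N(k_i)$. Let $\sigma$ generate the Galois group of $k_{i+1}/k_i$, of order $\ell$, and extend $\Pi_{i+1}$ to $G(k_{i+1})\rtimes\langle\sigma\rangle$. There is a root of unity $\zeta$ such that
\begin{equation}\label{shintani}
\Theta_{\Pi_i}(g^\ell)=\zeta\,\Theta_{\Pi_{i+1}}(g\sigma)\qquad\text{for almost all }g\in G(k_i).
\end{equation}
For $i=0$ this is Mok's twisted character identity for the standard base change, whose transfer factor is trivial. For $i\geq1$ it is the Shintani relation, proved for unitary representations by Badulescu--Henniart \cite{BH}.

Fix a character $\mathbf e$ of $k_0$ which is trivial on $\varpi\mO$ but not on $\mO$. On $\fg(k_i)$ we use the pairing $\ip XZ=\mathbf e(\mathrm{Tr}_{k_i/k_0}\tr XZ)$ and the self-dual measure, and $L^*$ denotes the dual of a lattice $L$.

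The restriction of $\psi$ to the Weil group of $k'$ is a sum of characters. So the Zelevinsky multisegment of $\Pi'$ consists of segments of characters, of lengths $\lambda_i$. Thus $\Pi'$ is a subquotient of $\Ind_P^{G(k')}\xi$, where $P$ is a parabolic subgroup with blocks $\lambda$ and $\xi$ is a character. Its nilradical $\fu_P$ has dimension $D$. Choose $\gamma$ in the centre of the Levi subalgebra such that $\xi(\exp Z)=\ip\gamma Z$ for $Z\in\fp$ in the domain of $\exp$. Let $|\psi|$ be the maximum of $1$ and the absolute values of the eigenvalues of $\gamma$.

\subsection{Choice of Characters}
Identify $\fg(k')$ with $\mathrm{End}(V)$, where $V=k'^N$. For $i=0,1$, a \emph{frame} over $k_i$ is a pair $(M,x)$ of the following kind. The group $M$ is the centralizer of a semisimple element of $\fg(k_i)$, so that $M(k')=\prod_aGL(V_a)$. The symbol $x$ is an ultrametric norm on $V$ for which the $V_a$ are orthogonal, and whose operator norm $|\cdot|_x$ is invariant under $\mathrm{Gal}(k'/k_i)$.

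Every such $M$ has a frame, by the Bruhat--Tits fixed point theorem. In the uniform regime, $x$ is a point in the building of $M(k_i)$, and the balls for $|\cdot|_x$ are the Moy--Prasad lattices. We write $\fg=\fm\oplus\fm^\perp$, and denote by $\fm(R)$ and $\fm({<}R)$ the closed and open balls of radius $R$ in $\fm$.

Let $R_0=1$ in the uniform regime, and let $R_0$ be a large constant in the fixed regime. A \emph{datum} over $k_i$ consists of:
\begin{itemize}
\item[-] a frame $(M,x)$ and a real number $R>R_0$;
\item[-] a central element $A\in\fm(k_i)$ whose eigenvalues $A_a$ on the $V_a$ satisfy $|A_a-A_b|>R$ for $a\neq b$;
\item[-] an element $Y\in\fm(k_i)$ with $|Y-A|_x\leq R$.
\end{itemize}
Put $\delta_{ab}=\max(R,|A_a-A_b|)$. In terms of the blocks of a matrix, define
\[
\|Z\|=\max_{a,b}\delta_{ab}^{1/2}|Z_{ab}|_x,\qquad\|X\|^*=\max_{a,b}\delta_{ab}^{-1/2}|X_{ab}|_x .
\]
Since $\delta_{ac}\leq\max(\delta_{ab},\delta_{bc})\leq\delta_{ab}\delta_{bc}/R$, we have
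\begin{equation}\label{norms}
\begin{gathered}
\|ZZ'\|\leq R^{-1/2}\|Z\|\|Z'\|,\qquad\|[Z,X]\|^*\leq R^{-1/2}\|Z\|\|X\|^*,\\
|\tr XZ|\leq\|X\|^*\|Z\|,\qquad\|[Y,Z]\|^*\leq\|Z\|,
\end{gathered}
\end{equation}
with equality in the last relation for $Z\in\fm^\perp$.

These inequalities control the nonlinear terms of the exponential, conjugation and Campbell--Hausdorff series. In the fixed regime, those terms have Lipschitz constant $O(R^{-1/2})$ on balls of bounded radius. In the uniform regime they have Lipschitz constant less than $1$ on the closed unit ball. To see that the denominators do no harm there, note that the norms take boundedly many values modulo powers of $|p|$. A bounded number of multiplications therefore gains a factor $|p|$, and $p$ is large.

For every field $k_i$ of the tower over which the datum is defined, put
\[
\Lambda_i=\{Z\in\fg(k_i):\|Z\|<1\},\qquad L_i=[k':k_0][k_i:k_0]\Lambda_i .
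\]
In the uniform regime, $L_i=\Lambda_i$ and $L_i^*=\{\|X\|^*\leq1\}$. In the fixed regime, $L_i^*$ lies between two bounded multiples of this ball. By \eqref{norms}, the formula $\chi_Y(\exp Z)=\ip YZ$ defines a character of the group $\exp\Lambda_i$. Let $\Pi_i^{\chi_Y}$ be the $\chi_Y$-eigenspace of $\exp L_i$, and let $m_i$ be its dimension.

In the uniform regime we need a finer invariant. Let $\Lambda_i^\sharp$ be the sum of $\Lambda_i$ and the closed unit ball of $\fm^\perp(k_i)$. The pairing $\ip Y{[Z,Z']}=\ip A{[Z,Z']}$ makes $\mV_i=\Lambda_i^\sharp/\Lambda_i$ a symplectic space over $\BF_p$. The group $\exp\Lambda_i^\sharp$ has a unique irreducible representation above $\chi_Y$, the Heisenberg representation. Its multiplicity in $\Pi_i$ is
\[
w_i=m_i/|\mV_i|^{1/2}.
\]
Over $k'$, let $L^+$ be the sum of $L'$ and the closed unit balls in the blocks with $a<b$. Its image in $\mV'$ is Lagrangian, so $w'$ is the multiplicity of the character $\chi_Y$ of $\exp L^+$.

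\subsection{Descent}
Restrict $\Theta_{\Pi_i}\circ\exp$ to a fixed invariant open and closed neighbourhood of $0$. In the uniform regime, take this to be the set of topologically nilpotent elements. The Fourier transform $T_i$ of this function is an invariant generalized function on $\fg(k_i)$, normalized so that $\int_{Y+L_i^*}T_i=m_i$.

By Harish-Chandra's submersion principle, $T_i$ restricts to an $M(k_i)$-invariant generalized function on the set of $X\in\fm(k_i)$ such that $\ad X$ is invertible on $\fm^\perp$. Restriction is transitive in $M$. For a compact open subset $U$ of this set, let $[U]_i$ be the \emph{average} of $T_i$ over $U$. If conjugation identifies the product of a compact transversal and $U$ with an open set $U'$, with Jacobian of constant absolute value, then $[U']_i=[U]_i$.

\begin{lemma}\label{descent}
Let $L$ be $L_i$ or $L^+$, and let $\fa=\{Z\in\fm^\perp:[Y,Z]\in L^*\}$. The map
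\[
\fa\times(Y+L^*\cap\fm)\to Y+L^*,\qquad(Z,X)\mapsto e^ZXe^{-Z},
\]
is a bijection whose Jacobian has constant absolute value. In particular,
\begin{equation}\label{avg}
[Y+L_i^*\cap\fm]_i=m_i/\vol(L_i^*)\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
The lattice $L^*$ is the sum of its intersections with $\fm$ and $\fm^\perp$. So the linear part $(Z,W)\mapsto[Z,Y]+W$ of the map is an isometry onto $L^*$. By \eqref{norms}, the remaining terms define a strict contraction of $L^*$ into itself.
\end{proof}

\subsection{Comparison With the Principal Series}

\begin{lemma}\label{bc}
We have $m_i\leq m_{i+1}$. In the uniform regime we also have $m_i=|\tr(\sigma\mid\Pi_{i+1}^{\chi_Y})|$ and $w_i\leq w_{i+1}$.
\end{lemma}

\begin{proof}
Put $L=\ell^{-1}L_{i+1}$, so that $L^\sigma=L_i$, and put $L^\dagger=\ell^{-1}L_i\oplus(1-\sigma)L$. Then $L_{i+1}\subset L^\dagger\subset\Lambda_{i+1}$, and $\exp L^\dagger$ is a $\sigma$-stable group. Let $L^-$ be a complement of $L^\sigma$ in $L$. The map
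\[
(Z,X)\mapsto\log\big(e^Xe^Z\sigma(e^{-X})\big),\qquad Z\in\ell^{-1}L_i,\quad X\in L^-,
\]
has linear part $Z+(1-\sigma)X$. As in Lemma \ref{descent}, it is a bijection onto $L^\dagger$ which preserves normalized Haar measures.

The character $\chi_Y$ is $\sigma$-invariant, so $\bar\chi_Y(g)\Theta_{\Pi_{i+1}}(g\sigma)$ is invariant under twisted conjugation by $\exp L$. Its average over $\exp L^\dagger$ therefore equals its average over $\exp(\ell^{-1}L_i)$, which is $\zeta^{-1}m_i$ by \eqref{shintani}. The first average is the trace of $\sigma$ on the $\chi_Y$-eigenspace of $\exp L^\dagger$. This space is contained in $\Pi_{i+1}^{\chi_Y}$, with equality in the uniform regime.

In that regime, write $\Pi_{i+1}^{\chi_Y}=\omega\otimes W$, with $\omega$ the Heisenberg representation. Then $\sigma$ acts by the tensor product of its Weil operator and an operator of finite order on $W$. The trace of the former has modulus $|\mV_{i+1}^\sigma|^{1/2}=|\mV_i|^{1/2}$; see \cite{Ge}. Hence $w_i\leq\dim W=w_{i+1}$.
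\end{proof}

\begin{proposition}\label{compare}
Fix a datum over $k_i$.
\begin{itemize}
\item[(i)] If $m_i\neq0$, there is $Y'\in Y+L'^*\cap\fm(k')$ which has the same eigenvalues as $\gamma$ and satisfies $\rank(\ad Y'\mid\fm)\leq2D-\dim\fm^\perp$.
\item[(ii)] Let $\beta$ be the number of orbits of $\exp(L'\cap\fm)$ on the full flag variety of $M(k')$. Then $m_i\ll\beta$ in the fixed regime, and $w_i\leq N!\,\beta$ in the uniform regime.
\end{itemize}
\end{proposition}

In (i) we have $|Y'-Y|_x\ll R^{1/2}$, with implied constant $1$ in the uniform regime.

\begin{proof}
Let $L=L'$ in the fixed regime and $L=L^+$ in the uniform regime. By Lemma \ref{bc}, it suffices to study the multiplicity of the character $\chi_Y$ of $\exp L$ in $\Ind_P\xi$. Each orbit of $\exp L$ on the flags of type $\lambda$ contributes at most $1$.

Suppose that the orbit of a flag $\mathcal F$ contributes, and conjugate $(P,\gamma)$ so that $P$ is the stabilizer of $\mathcal F$. Then $Y-\gamma$ pairs trivially with $L\cap\fp$, so $Y+L^*$ meets $\gamma+\fu_P$. By Lemma \ref{descent}, a point of the intersection has the form $X=e^ZY'e^{-Z}$, with $Z\in\fa$ and $Y'\in Y+L^*\cap\fm$. It has the eigenvalues of $\gamma$. Since $[X,\fp]\subset\fu_P$, the kernel of $\ad X$ has dimension at least $N^2-2D$. As $\ad Y'$ is invertible on $\fm^\perp$, this proves (i).

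The flag $e^{-Z}\mathcal F$ is stable under $Y'$, whose blocks have disjoint spectra. It is therefore a sum of flags in the $V_a$. Such flags form at most $N!$ partial flag varieties of $M(k')$, so they meet at most $N!\,\beta$ orbits of $\exp L$. In the uniform regime, $\fa=L^+\cap\fm^\perp\subset L$. In the fixed regime, $\exp\fa$ lies in a group containing $\exp L$ with bounded index. This proves (ii).
\end{proof}

\begin{lemma}\label{depth}
If $\Pi_0^{K_n}\neq0$, then $|\psi|\leq q^{n-1+c}$. Every member of $\Pi_\psi$ has depth at most $\log_q|\psi|+c$.
\end{lemma}

\begin{proof}
We use data with $M=G$ and $A=0$. The dual of $\log K_n$ lies in a ball of radius $q^{n-1+c}$. Take $R$ slightly larger than this, decompose the ball into cosets of $L_0^*$, and apply Proposition \ref{compare}(i). This gives the first claim.

Suppose that $v$ is good and that $\pi\in\Pi_\psi$ has depth $s>0$. By \cite{MP}, it contains the character attached to a coset $Y+\fg({<}q^s)$ at some point $x$, where $|Y|_x=q^s$ and the leading term of $Y$ is not nilpotent. Every element of the corresponding coset over $k'$ has an eigenvalue of absolute value $q^s$. So $q^s\leq|\psi|$ by Proposition \ref{compare}(i).

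At any other place, fix $x$. Let $R>R_0$ be the least power of $q$ such that $\pi$ has a vector fixed by $\exp(\fg(R)^*)$. Then $\pi$ contains $\chi_Y$ for some $Y\in\fg(R)$. If $R/|\psi|$ is large, Proposition \ref{compare}(i) shows that the rescaling of $Y+L_0^*$ to the unit ball is a small set close to the nilpotent cone. Each nilpotent element of $\fg(1)$ has a neighbourhood that can be conjugated into $\fg(q^{-1})$. By compactness, $Y+L_0^*$ can be conjugated into $\fg(R/q)$, which contradicts the minimality of $R$. Hence $R\ll|\psi|$.
\end{proof}

\section{Fixed Vectors in Arthur Packets}

\subsection{A Fixed Place}\label{s:fixed}

\begin{proposition}\label{fixedplace}
In the fixed regime, $\dim\Pi_0^{K_n}\ll_\eps q^{n(D+\eps)}$.
\end{proposition}

\begin{proof}
Everything is taken over $k_0$. Fix an even power $u$ of $\varpi$ such that $Q=|u|^{-1}$ satisfies $Q^\eps>2\,N!$, and restrict $R$ to powers of $Q$. For a frame $(M,x)$, put $D_M=D-\frac12\dim\fm^\perp$ and
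\[
\Phi_M(\psi,A,R)=|\det(\ad A\mid\fm^\perp)|^{1/2}\,R^{-D_M-\eps}\int_{A+\fm(R)}T_0 ,
\]
where $A$ and $R$ are as in a datum and $\fm$ carries a fixed Haar measure. We prove by induction on $\dim M$ that $\Phi_M$ is bounded for each frame. The case $M=G$, $A=0$ is the proposition.

Let $a(R)$ be the supremum of $\Phi_M$ over $\psi$ and $A$. For fixed $R$, we have $\vol(L_0^*)=[L_0^*:L_0]^{1/2}\asymp|\det(\ad A\mid\fm^\perp)|^{1/2}$. So $a(R)$ is finite, by \eqref{avg} and Proposition \ref{compare}(ii). Suppose that it is unbounded. Then there are $R_j\to\infty$ with $a(R_j)\to\infty$ and $a(R_j)\geq a(R_j/Q)$. Choose $\psi_j$ and $A_j$ with $\Phi_M(\psi_j,A_j,R_j)\geq a(R_j)/2$.

\emph{The limit measure.} Let $t_j$ be the power of $u$ with $|t_j|=R_j$. For a compact open set $U\subset\fm(1)$, put
\[
\mu_j(U)=\int_{A_j+t_jU}T_0\Big/\int_{A_j+\fm(R_j)}T_0 ,
\]
where $T_0$ is attached to $\psi_j$. The cosets in \eqref{avg} have radius $O(R_j^{1/2})$, so $0\leq\mu_j(U)\leq1$ for large $j$. A subsequence thus converges to a probability measure $\mu$ on $\fm(1)$. It satisfies $\mu(gUg^{-1})=\mu(U)$ whenever $g\in M(k_0)$ and both sets lie in $\fm(1)$.

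By Proposition \ref{compare}(i), each $X$ in the support of $\mu$ is a limit of elements $X_j\in\fm(k')$ such that $\rank(\ad X_j\mid\fm)\leq2D_M$ and $A_j+t_jX_j$ has the eigenvalues of $\gamma_j$. The first property shows that the orbit of $X$ has dimension at most $2D_M$. The second leaves, for each $j$, at most $N!$ possibilities for the characteristic polynomials of the blocks. The same bound then holds on the support of $\mu$, which is therefore contained in finitely many $M(k_0)$-orbits. On each orbit, $\mu$ is the restriction to $\fm(1)$ of an invariant measure.

\emph{Case 1: every point of the support has central semisimple part.} There is a central $S\in\fm(1)$ such that the elements with semisimple part $S$ have measure at least $1/N!$. Since $u$ is a square, dilation by $u$ multiplies the invariant measure on a nilpotent orbit $O$ by $Q^{-\dim O/2}$. Hence $\mu(S+u\,\fm(1))\geq Q^{-D_M}/N!$. It follows that
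\[
a(R_j/Q)\geq\Phi_M(\psi_j,A_j+t_jS,R_j/Q)\geq(1-o(1))\frac{Q^\eps}{2\,N!}\,a(R_j),
\]
which is a contradiction. This case includes the base of the induction, where $M$ is a torus.

\emph{Case 2: some $X$ in the support has non-central semisimple part $S$.} Let $M_1$ be the centralizer of $S$ in $M$, and choose a frame $(M_1,x_1)$. Then $(M,x_1)$ is also a frame, and $|S|_{x_1}\leq1$. Take a power $\rho$ of $Q$ smaller than the absolute values of the nonzero roots of $S$ on $\fm$, and a lattice $\mathfrak c\subset\fm\cap\fm_1^\perp$. If both are small enough, conjugation identifies $\exp(\mathfrak c)\times(S+\fm_1(\rho))$ with a neighbourhood $\Omega$ of $S$ in the unit ball of $(\fm,x_1)$, with Jacobian of constant absolute value.

Since $S$ lies in the closure of the orbit of $X$, some compact open neighbourhood $U\subset\fm(1)$ of $X$ can be conjugated into $\Omega$. We have $\mu(U)>0$. Using \eqref{avg} for the frame $(M,x_1)$, we find for large $j$ that
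\[
\int_{A_j+\fm(R_j)}T_0\ll\int_{A_j+t_jU}T_0\leq\int_{A_j+t_j\Omega}T_0\ll R_j^{\Delta}\int_{A_j+t_jS+\fm_1(\rho R_j)}T_0 ,
\]
where $\Delta=\dim M-\dim M_1$. Now $D_{M_1}=D_M-\Delta/2$, and
\[
|\det(\ad(A_j+t_jS)\mid\fm_1^\perp)|\asymp R_j^\Delta\,|\det(\ad A_j\mid\fm^\perp)| .
\]
Therefore $\Phi_M(\psi_j,A_j,R_j)\ll\Phi_{M_1}(\psi_j,A_j+t_jS,\rho R_j)$. The right-hand side is bounded by induction, which contradicts $a(R_j)\to\infty$.
\end{proof}

\subsection{The Smallest Scale}\label{s:zero}
The constant in Proposition \ref{fixedplace} is not controlled as $v$ varies, so we now turn to the uniform regime. Let $(M,z)$ be a frame over $k_0$, and let $\sM/\BF_q$ be the reductive quotient of the parahoric subgroup at $z$. It is a product of restrictions of scalars of unitary and general linear groups, and $\sM(\BF_{q^2})$ is a product of general linear groups. Let $\sigma$ be the Frobenius.

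A nilpotent element $e$ of the Lie algebra of $\sM$, placed in an $\mathfrak{sl}_2$-triple, defines a character $\chi_e$ of the unipotent subgroup $\sU$ with weights $\leq-2$. We write $\rho^{e}$ for the corresponding eigenspace in a representation $\rho$.

\begin{lemma}\label{finite}
Let $\rho$ be an irreducible representation of $\sM(\BF_{q^2})\rtimes\langle\sigma\rangle$, and let the triple be defined over $\BF_q$. Then $|\tr(\sigma\mid\rho^{e})|\ll(\dim\rho^{e})^{1/2}$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is irreducible on $\sM(\BF_{q^2})$, since otherwise the trace vanishes. By Kawanaka's Shintani descent \cite{Ka77}, there is an irreducible representation $\rho_0$ of $\sM(\BF_q)$ with $\tr\rho(g\sigma)=\pm\tr\rho_0(g^2)$ for $g\in\sM(\BF_q)$, the sign being constant. (For two factors interchanged by $\sigma$ this is elementary.) Averaging over $\sU$ as in Lemma \ref{bc} gives
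\begin{equation}\label{finbc}
|\tr(\sigma\mid\rho^{e})|=\dim\rho_0^{e}.
\end{equation}

Let $b$ be the dimension of the weight $1$ space. Then $q^{-b/2}\dim\rho_0^e$ is the multiplicity of $\rho_0$ in the generalized Gelfand--Graev representation of $e$. We use two results of Kawanaka \cite[\S3.2]{Ka85} for finite general linear and unitary groups; see also \cite{AT}.
\begin{itemize}
\item[-] There is a unique maximal nilpotent orbit $O(\rho_0)$ for which this multiplicity is nonzero.
\item[-] If $\rho_0$ is unipotent, the multiplicity is, up to sign, a Kostka--Foulkes polynomial evaluated at $\pm q$. This polynomial is zero unless $e\in\overline{O(\rho_0)}$, and is then monic of degree $\frac12(\dim O(\rho_0)-\dim O_e)$.
\end{itemize}
Every irreducible character is, up to sign, Lusztig induced from a twist of a unipotent character. On unipotent elements it thus agrees with a bounded integer combination of unipotent characters. The two facts show that $O(\rho_0)$ is the unique maximal orbit occurring in this combination. As $q$ is large, we get
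\[
\dim\rho_0^e\asymp q^{(b+\dim O(\rho_0)-\dim O_e)/2}\qquad\text{whenever }\rho_0^e\neq0 .
\]
The same holds for $\rho$, with $q^2$ in place of $q$. Finally, \eqref{finbc} applied to an element of $O(\rho_0)$ shows that $O(\rho_0)\subset\overline{O(\rho)}$. The lemma follows.
\end{proof}

Now let $A\in\fm(k_0)$ be central, with $|A_a-A_b|>1$ for $a\neq b$. Take a cocharacter of $M$ over $k_0$ or $k_1$ whose weight spaces are orthogonal for $z$. Let $e\in\fm$ have weight $\kappa\in\{1,2\}$ and satisfy $|e|_z\leq1$. For small $\eta>0$, define a norm $y$ by $|Z|_y=q^{j\eta}|Z|_z$ for $Z$ of weight $j$. Then
\begin{equation}\label{smalldatum}
(M,y),\qquad R=q^{(2\kappa-1)\eta},\qquad A,\qquad Y=A+e
\end{equation}
is a datum. The group $\exp(\Lambda_i\cap\fm)$ is the inverse image of the subgroup $\sU_\kappa\subset\sM$ with weights $\leq-\kappa$.

\begin{lemma}\label{terminal}
Suppose that $\kappa=2$, and that $e$ and the cocharacter come from an $\mathfrak{sl}_2$-triple in the unit ball of $(\fm(k_0),z)$. Then the datum \eqref{smalldatum} satisfies
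\[
[Y+L_0^*\cap\fm]_0\ll[Y+L_1^*\cap\fm]_1^{1/2}.
\]
\end{lemma}

\begin{proof}
Since $k_1/k_0$ is unramified, $|\mV_1|=|\mV_0|^2$ and $\vol(L_1^*)=\vol(L_0^*)^2$. By \eqref{avg}, we must show that $w_0\ll w_1^{1/2}$.

First consider the datum with frame $(M,z)$, with $Y=A$, and with $R$ just above $1$. Let $\mV$ and $\omega$ be its symplectic space and Heisenberg representation over $k_1$. The group $M(k_1)_{z,0}\rtimes\langle\sigma\rangle$ preserves $\chi_A$ and $\fm^\perp$, so it acts on the Heisenberg group through $Sp(\mV)$. We let it act on $\omega$ by the Weil representation \cite{Ge}. Then $\Pi_1^{\chi_A}=\omega\otimes W$, where $W$ is a representation on which $M(k_1)_{z,0+}$ acts by $\chi_A$.

On $M(k_1)_{z,0+}$, the character $\chi_A$ factors through the determinants of the blocks. Projecting units to principal units extends it to a $\sigma$-invariant character of $M(k_1)_{z,0}$. After twisting by the inverse of this extension, $W$ is a representation of $\sM(\BF_{q^2})\rtimes\langle\sigma\rangle$.

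Passing to a datum \eqref{smalldatum} enlarges $\Lambda_1\cap\fm^\perp$ by the negative weight space $\mV_{<0}$. The space of invariants $\omega^{\mV_{<0}}$ is the Heisenberg representation of the new datum. The group $\sU_\kappa$ maps to the unipotent radical of the stabilizer of $\mV_{<0}$, so it acts trivially on this space \cite[Theorem 2.4]{Ge}. Thus
\begin{equation}\label{factor}
\Pi_1^{\chi_Y}=\omega^{\mV_{<0}}\otimes W^{(\sU_\kappa,\chi_e)},\qquad w_1=\dim W^{(\sU_\kappa,\chi_e)} .
\end{equation}

We claim that $W$ has bounded length. Choose a cocharacter over $k_1$ which is regular in $M$ and gives weight $1$ to the simple roots of $\sM(\BF_{q^2})$. For instance, in each general linear factor of $M(k_1)$, give consecutive weights to a basis adapted to $z$, listing the vectors of each factor of $\sM$ together. Take $\kappa=1$. Then $\exp(L'\cap\fm)$ is a pro-$p$ Iwahori subgroup of $M(k')$, so $w_1\leq N!^2$ by Proposition \ref{compare}(ii). As $e$ varies, $\chi_e$ runs through the characters of the maximal unipotent subgroup $\sU_1$, and these form at most $2^N$ orbits under the diagonal torus. By the theorem of Gelfand and Graev, every irreducible representation of a finite general linear group contains one of them. The claim now follows from \eqref{factor}.

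For the datum of the lemma, \eqref{factor} and the proof of Lemma \ref{bc} give $w_1=\dim W^e$ and $w_0=|\tr(\sigma\mid W^e)|$. We conclude by applying Lemma \ref{finite} to each constituent of $W$.
\end{proof}

\subsection{Large Inert Places}\label{s:large}

\begin{proposition}\label{sqrt}
There is $C=C(N)$ such that, in the uniform regime,
\[
\dim\Pi_0^{K_n}\leq C^n\big(\dim\Pi_1^{K_n}\big)^{1/2}.
\]
\end{proposition}

\begin{proof}
A lattice coset $U\subset\fm(k_0)$ extends to a coset in $\fm(k_1)$, so it has two averages $[U]_0$ and $[U]_1$. We say that $U$ is \emph{$B$-bounded} if $[U]_0\leq B[U]_1^{1/2}$. All the averages below are nonnegative by \eqref{avg} and the identities of Steps 1 and 2.

A \emph{state} consists of the following objects over $k_0$:
\begin{itemize}
\item[-] a frame $(M,x)$ and a real number $s>0$;
\item[-] a central $A\in\fm$ with $|A_a-A_b|\geq q^s$ for $a\neq b$;
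\item[-] a possibly zero $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fm$ with $|e|_x\leq q^s$, $|h|_x\leq1$ and $|f|_x\leq q^{-s}$.
\end{itemize}
Its coset is $A+e+\fm({<}q^s)$. The initial state has $M=G$, $x$ hyperspecial, $s=n-\frac12$ and $A=e=0$. Its coset is dual to $\log K_n$, so we must prove that it is $C^n$-bounded.

\emph{Step 1: from cosets to states.} Consider a coset $A+Y+\fm({<}q^s)$, where $s>0$, $Y\in\fm(q^s)$ and $|A_a-A_b|>q^s$. We show that it has the same two averages as the coset of a state with the same $x$ and $s$.

Group the eigenvalues of $Y$ on each $V_a$ into classes modulo elements of absolute value less than $q^s$. By the Chinese remainder theorem, the spectral projectors of these classes have norm at most $1$. Let $S$ act on each spectral subspace by the mean of the eigenvalues in the class. This construction is canonical, so $S\in\fm(k_0)$. If $M_1$ is the centralizer of $S$ in $M$, then $(M_1,x)$ is a frame, $Y\in\fm_1$, and the leading term of $Y-S$ is nilpotent.

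Thus $\ad Y$ multiplies norms on $\fm\cap\fm_1^\perp$ by $q^s$. As in Lemma \ref{descent}, conjugating by the exponential of the open unit ball of $\fm\cap\fm_1^\perp$ gives
\[
[A+Y+\fm({<}q^s)]_i=[(A+S)+(Y-S)+\fm_1({<}q^s)]_i\qquad(i=0,1).
\]
As $p$ is large, a coset with nilpotent leading term contains the element $e$ of a triple satisfying the bounds above; see \cite[\S4]{MP} and \cite[\S4.3]{DeB2}. This gives the required state.

\emph{Step 2: moving along a line.} Fix a state. The weight spaces of $h$ are orthogonal for $x$, since $|h|_x\leq1$ and $p$ is large. For $0\leq t\leq s/2$, define $x_t$ by $|Z|_{x_t}=q^{-jt}|Z|_x$ for $Z$ of weight $j$. Using balls for $x_t$, put
\[
U_t=A+e+\fm({<}q^{s-2t}),\qquad\sV^t=\fm(q^{s-2t})/\fm({<}q^{s-2t}).
\]
Call $t$ a \emph{wall} if $t=s/2$ or if $\sV^t$ has a weight different from $2$. There are $O(s+1)$ walls, and $U_t$ is constant between them. The cosets $U_{t+}$ and $U_{t-}$ just after and just before $t$ are the translates by $A$ of the inverse images of $\bar e+\sV^t_{>2}$ and $\bar e+\sV^t_{<2}$ respectively.

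Let $\sM_t$ be the reductive quotient at $x_t$. By $\mathfrak{sl}_2$-theory, $\ad\bar e$ maps the weight $j$ part of its Lie algebra onto $\sV^t_{j+2}$ for $j>0$. So $\bar e+\sV^t_{>2}$ is a single orbit of the positive weight subgroup, over both $\BF_q$ and $\BF_{q^2}$. Hence $U_{0+}$ is a disjoint union of conjugates of $U_0$. If $t$ is the first positive wall, we obtain
\[
[U_0]_i=[U_{t-}]_i\qquad(i=0,1).
\]
If $t=s/2$, then $U_{t-}$ is the coset of Lemma \ref{terminal} for $z=x_{s/2}$, and so $U_0$ is $O(1)$-bounded.

\emph{Step 3: crossing a wall.} Suppose that $t<s/2$, and let $\sA$ be the affine space $\bar e+\sV^t_{<2}$ over $\BF_q$. For $\bar Y\in\sV^t$, put $\phi_i(\bar Y)=[A+Y+\fm({<}q^{s-2t})]_i$. Then $[U_0]_0$ is the mean of $\phi_0$ on $\sA(\BF_q)$, and $[U_0]_1$ is the mean of $\phi_1$ on $\sA(\BF_{q^2})$. We claim that if $\phi_0\leq B\phi_1^{1/2}$ on $\sA(\BF_q)$, then $U_0$ is $O(B)$-bounded.

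Over $\bar\BF_q$, the $\sM_t$-module $\sV^t$ is a space of representations of a union of cyclic and linear quivers. Stabilizers are unit groups of algebras, hence connected. By Lang's theorem, $\phi_1$ is therefore constant on the $\BF_{q^2}$-points of each geometric orbit $O$. If $\phi_1(\bar Y)\neq0$, then Proposition \ref{compare}(i) leaves boundedly many possibilities for the leading terms of the eigenvalues of the blocks of $Y$. By the classification of representations of such quivers, $\phi_1$ is supported on boundedly many orbits.

Any variety $X/\BF_q$ of bounded complexity satisfies $|X(\BF_q)|\ll|X(\BF_{q^2})|^{1/2}$. For geometrically irreducible components this follows from the Lang--Weil estimates. The rational points of the other components lie on a subvariety of smaller dimension and bounded complexity, to which induction applies. Taking $X=O\cap\sA$, we get
\[
\sum_{\sA(\BF_q)}\phi_0\ll B\sum_O\big(|(O\cap\sA)(\BF_{q^2})|\,\phi_1(O)\big)^{1/2}\ll B\Big(\sum_{\sA(\BF_{q^2})}\phi_1\Big)^{1/2}.
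\]
Dividing by $q^{\dim\sA}$ proves the claim.

\emph{Step 4: termination.} Step 1 attaches a new state, with parameter $s-2t$, to each $\bar Y\in\sA(\BF_q)$. If $S$ is not central, then $M$ becomes smaller.

If $S$ is central, then $\bar Y-\bar S$ is a nilpotent element of $\bar e+\sV^t_{<2}$. It degenerates to $\bar e$ under the cocharacter combined with scaling. So the ranks of its powers, at each vertex of the quiver, are at least those of $\bar e$. These ranks classify nilpotent orbits. Hence either their sum increases, or $\bar Y-\bar S$ is conjugate to $\bar e$ under $\sM_t(\BF_q)$. In the latter case we choose the new state to have the same triple, with $A+S$ in place of $A$, and we continue along the same line.

It follows that each branch of the recursion changes line a bounded number of times. It therefore reaches Lemma \ref{terminal} after $O(n)$ walls. Each wall costs a bounded factor, so the initial coset is $C^n$-bounded.
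\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
At split places, apply Theorem \ref{GLbound}. At non-split places, \eqref{pure} reduces us to pure parameters. If $v$ is good, then Proposition \ref{sqrt} and Theorem \ref{GLbound}, with $Q=q^2$, give $\dim_n(\psi)\ll_\eps C^nq^{n(D+\eps)}$. Once $q$ is large in terms of $\eps$, all the constants are absorbed by a further factor $q^{n\eps}$. Proposition \ref{fixedplace} covers the finitely many remaining non-split places.
\end{proof}

\section{Limit Multiplicity}\label{s:global}

\subsection{Level Structures}
We return to the global notation. Put
\[
\mM(\pi,\fn)=\sum_{\pi_f}m(\pi\otimes\pi_f)\dim\pi_f^{K(\fn)},
\]
where $m$ is the multiplicity in the discrete spectrum of $G$. This is the sum of the multiplicities of $\pi$ over the $G_\infty$-orbits in $G(F)\backslash G(\BA)/K(\fn)$.

The orbits that meet $K(1)$ are copies of $\Gamma(\fn)\backslash G_\infty$, and there are $[K(1):\Gamma(1)K(\fn)]$ of them. The determinant of $\Gamma(1)$ is finite. So this index is $\gg_\eps|\fn|^{1-\eps}$, and it is $\gg|\fn|$ if the prime factors of $\fn$ lie in a fixed finite set. Theorem \ref{main}(i) therefore follows from
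\begin{equation}\label{adelic}
\mM(\pi,\fn)\ll_\eps|\fn|^{r(\pi)+1+\eps}.
\end{equation}
In proving this we may assume that $\fn=\prod\fp_v^{n_v}$ is divisible by every prime that is not good.

\subsection{Counting Parameters}
The following lemma is a variant of Rodier's approximation of Whittaker functionals by compact subgroups.

\begin{lemma}\label{whittaker}
Let $H$ be a quasisplit unitary or general linear group over $F_v$. Let $B$ be a Borel subgroup, with unipotent radical $U$, whose maximal torus has an apartment containing the vertex $x$ that defines the $K_n$. Let $\xi$ be a character of $U$ which is trivial on $U\cap K_n$ and nontrivial on $U_\alpha\cap K_{n-1}$ for each simple root $\alpha$. Then every $\xi$-generic irreducible representation of depth at most $n-1$ has a nonzero $K_n$-fixed vector on which $U\cap K_0$ acts by $\xi$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the Whittaker functional. The representation is spanned by vectors fixed by groups $H_{y,(n-1)+}$, so $\mathcal W(w)\neq0$ for one such vector $w$. After translating by $U$, we may assume that $y$ lies in the apartment.

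Then $\xi$ is trivial on $U\cap H_{y,(n-1)+}$, which forces $\alpha(y-x)\leq0$ for all simple $\alpha$. Hence $w$ is fixed by the intersection of $K_n$ with the opposite Borel subgroup. By the Iwahori factorization, the average of $w$ over $U\cap K_n$ is $K_n$-fixed. Now project it to the $\xi$-eigenspace of $U\cap K_0$. Neither operation changes the value of $\mathcal W$.
\end{proof}

We also need a standard bound. Let $H$ be a unitary group over $F$, and fix a compact open subgroup $K\subset H(\BA_f)$ and a discrete series representation $\sigma_\infty$. For every finite-dimensional smooth representation $\rho$ of $K$,
\begin{equation}\label{trivial}
\sum_{\sigma_f}m(\sigma_\infty\otimes\sigma_f)\dim\mathrm{Hom}_K(\rho,\sigma_f)\ll\dim\rho .
\end{equation}
Indeed, these representations are cuspidal by a theorem of Wallach, and cuspidal cohomology injects into cohomology by a theorem of Borel. So the left side is at most the dimension of the cohomology of finitely many fixed arithmetic groups, with coefficients of dimension $O(\dim\rho)$. These groups have resolutions of finite type.

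\begin{proposition}\label{count}
Consider the cuspidal parameters $\tau$ of $U(T)$ which have a given discrete component at infinity, are unramified outside $\fn$, and are such that the members of $\Pi_{\tau_v}$ have depth at most $n_v-1+c$ for $v\mid\fn$. Their number is $\ll_\eps|\fn|^{T(T+1)/2+\eps}$.
\end{proposition}

\begin{proof}
For $v\mid\fn$, choose $\xi_v$ as in Lemma \ref{whittaker} with $n=n_v+c$. It defines a character of $J_v=(U\cap K_0)K_n$, a subgroup of index $\ll q^{n_vT(T+1)/2}$ in $K_0$. Since $\tau$ is simple, every member of its global packet occurs in the discrete spectrum \cite[Theorem 2.5.2]{Mok}. Choose the member which is a fixed discrete series at infinity, is $\xi_v$-generic at $v\mid\fn$, and is unramified elsewhere. Now apply Lemma \ref{whittaker}, and \eqref{trivial} with $\rho=\otimes_v\Ind_{J_v}^{K_0}\xi_v$.
\end{proof}

\subsection{Upper Bounds}

\begin{proof}[Proof of Theorem \ref{main}(i)]
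By linear independence of characters, we may choose $f_\infty$ with trace $1$ on $\pi$ and trace $0$ on the finitely many other irreducible representations with the same infinitesimal character. Put $f=f_\infty\bar1_{K(\fn)}$. Then $\mM(\pi,\fn)=\sum_\psi\tr(f\mid L^2_\psi)$.

Consider a nonzero term of \eqref{stf}, where $\psi=\boxplus\tau_i\boxtimes\nu(d_i)$ has type $\lambda$ and $\psi^H=\psi_1\times\psi_2$. Its archimedean factor is bounded, and its nonvanishing implies that $\lambda$ is a type of $\pi$. For $v\nmid\fn$, the fundamental lemma shows that $\psi_v$ is unramified and that the local factor has modulus $1$. For $v\mid\fn$, Lemma \ref{transfer} and Theorem \ref{local} give
\begin{equation}\label{localfactor}
|f_v^H(\psi_v^H)|\ll q^{n_vN_1N_2}\dim_{n_v+c}(\psi_{1,v})\dim_{n_v+c}(\psi_{2,v})\ll_\eps q^{n_v(D(\lambda)+\eps)}.
\end{equation}
So each $\psi$ contributes $O_\eps(|\fn|^{D(\lambda)+\eps})$.

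The nonvanishing of \eqref{localfactor} also implies that the members of $\Pi_{\tau_{i,v}}$ have depth at most $n_v-1+c$. At split places this holds because depth depends only on the cuspidal support. At non-split places, \eqref{pure} and the first part of Lemma \ref{depth} give $|\tau_{i,v}|\leq q^{n_v-1+c}$. We then apply the second part of that lemma to $\tau_{i,v}$, keeping the same field $k'$. Twists by $\chi_-$ only affect $c$.

By Proposition \ref{count}, the number of contributing $\psi$ with given $(T_i,d_i)$ is thus $\ll_\eps|\fn|^{\sum T_i(T_i+1)/2+\eps}$. Since $\sum_{d_i=d}T_i=m_d$, we have $\sum_iT_i(T_i+1)\leq\sum_dm_d(m_d+1)$. This proves \eqref{adelic}.
\end{proof}

\begin{proposition}\label{noeps}
Suppose that the only type of $\pi$ is $(2k,1^{N-2k})$, with $k\geq1$, and that the prime factors of $\fn$ lie in a fixed finite set. Then $m(\pi,\fn)\ll|\fn|^{N(N-2k)}$.
\end{proposition}

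\begin{proof}
Combine the first inequality of \eqref{localfactor} with \eqref{pure}. This bounds a term of \eqref{stf} by $|\fn|^{2k(N-2k)+T_1T_2}$ times the dimensions of fixed vectors, at level a bounded multiple of $\fn$, in three packets. One is a character of $U(2k)$, and there are $O(|\fn|)$ of these. The other two are generic packets of $U(T_1)$ and $U(T_2)$ which are discrete at infinity, where $T_1+T_2=N-2k$.

At a real place, all characters of the centralizer of a discrete parameter are realized as the signature varies. So every finite part in such a generic packet is automorphic, with discrete series at infinity, on one of finitely many unitary groups that are quasisplit at all finite places. This uses only the multiplicity formula for generic parameters, which is proved in \cite{KMSW}. By \eqref{trivial}, the packets of $U(T_i)$ contribute $O(|\fn|^{T_i^2})$ in total. Since $T_1T_2+T_1^2+T_2^2\leq(N-2k)^2$, we get $\mM(\pi,\fn)\ll|\fn|^{N(N-2k)+1}$.
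\end{proof}

\subsection{Lower Bounds}

\begin{lemma}\label{splitlower}
Let $v$ be split, and let $\psi=\oplus_d\tau_d\boxtimes\nu(d)$ have type $\lambda$, where each $\tau_d$ is tempered and has a $K_n$-fixed vector. Then $\dim_n(\psi)\gg q^{nD(\lambda)}$.
\end{lemma}

\begin{proof}
By the formula for the fixed vectors of an induced representation, we may assume that $\psi=\tau\boxtimes\nu(d)$ with $\tau$ of rank $T$. The Jacquet module of $\pi_\psi$ for the Levi subgroup $GL_T^d$ has a generic subquotient \cite[\S8]{Ze}, which has depth at most $n-1$. The space $\pi_\psi^{K_n}$ surjects onto the fixed vectors of the Jacquet module. By Lemma \ref{whittaker}, it therefore has an eigenvector for $U(\mO/\varpi^n)$ whose character is primitive on the $j$-th simple root whenever $T\nmid j$.

Let $V_j\subset\pi_\psi^{K_n}$ be the eigenspace for the columns $j+1,\dots,N$ of $U$. The group $GL_j(\mO)$ preserves $V_{j+1}$, and permutes the primitive characters of column $j+1$ transitively. Hence $\dim V_{j+1}\gg q^{nj}\dim V_j$ if $T\nmid j$. Since $V_1\neq0$, the lemma follows from $\sum_{j<N,\,T\nmid j}j=d^2T(T-1)/2=D(\lambda)$.
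\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\lambda$ be a type of $\pi$ with $r(\lambda)=r(\pi)$. Choose $\psi_\infty=\oplus_d\tau_{d,\infty}\boxtimes\nu(d)$ of type $\lambda$ whose packet contains $\pi$. Let $S$ be a finite set of finite places containing a split place, a non-split place, and all places that are not good. Enlarge $S$ so that $G(F)\backslash G(\BA_f)/K(1)$ has representatives supported in $S$. Let $\fn$ be a product of split primes outside $S$.

\emph{Parameters.} For $v\in S$ and each $d$ with $m_d\neq0$, fix a parameter $\rho_{d,v}$ of rank $m_d$ which is irreducible on the Weil group of $E_v$, or of $F_v$ if $v$ splits. At non-split places we require it to be conjugate self-dual of parity $(-1)^{N-d}$. Such parameters exist: take $K_0/F_v$ of degree $m_d$ with $K=K_0\otimes E_v$ a field, induce a character of $K^\times/K_0^\times$ in general position, and twist by $\chi_-$ if necessary.

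Let $\mathcal T_d$ be the set of cuspidal parameters of rank $m_d$ with components $\tau_{d,\infty}$ and $\rho_{d,v}$ (up to unramified twist at split $v\in S$) that have $K(\fn)$-fixed vectors outside $S$. Apply the simple trace formula \cite[\S7]{Ar} on $U(m_d)$. Use pseudo-coefficients at infinity and at the non-split places of $S$, truncated supercuspidal coefficients at the split places of $S$, and $\bar1_{K(\fn)}$ elsewhere.

A semisimple class that contributes has a characteristic polynomial in a fixed finite set, congruent to $(X-1)^{m_d}$ modulo $\fn$. So for large $|\fn|$ only the identity contributes. On the spectral side, the split supercuspidal component forces the parameter to be cuspidal, so all local components are tempered. We obtain
\[
\sum_{\tau\in\mathcal T_d}\prod_{v\mid\fn}\dim\tau_v^{K_{n_v}}\gg_\eps|\fn|^{m_d^2-\eps}.
\]
By Theorem \ref{GLbound}, this implies that $|\mathcal T_d|\gg_\eps|\fn|^{m_d(m_d+1)/2-\eps}$.

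\emph{Test functions.} Let $\psi=\boxplus_d\tau_d\boxtimes\nu(d)$ with $\tau_d\in\mathcal T_d$. At a non-split $v\in S$, the parameter $\psi_v$ does not depend on the $\tau_d$. Up to sign, its stable character is the Aubert dual of the stable character of the discrete parameter obtained by exchanging the two copies of $SL_2$; see \cite[Appendix A]{Xu} and \cite{AGIKMS}. The two characters agree up to sign on the elliptic set. By the orthogonality relations, they are nonzero at some regular elliptic element.

This element transfers to $G_v$. Choose $f_v$ whose orbital integrals are $1$ on all rational classes within the stable classes near it, and $0$ elsewhere. This is a stabilizing function in the sense of Labesse. Its transfers to proper elliptic endoscopic groups vanish, and $f_v^{U(N)}(\psi_v)\neq0$.

At split $v\in S$, take $f_v=\bar1_{K_n}$ for a large fixed $n$. Take $f_\infty$ as in the proof of (i), and $\bar1_{K(\fn)}$ at the other places. Only the term $H=U(N)$ survives in \eqref{stf}, and Lemma \ref{splitlower} gives $|\tr(f\mid L^2_\psi)|\gg_\eps|\fn|^{D(\lambda)-\eps}$. The fixed function $f_S$ is bi-invariant under $K(\fn_1)$ for some $\fn_1$ supported in $S$. Summing over $\psi$, we find
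\[
\mM(\pi,\fn_1\fn)\gg\sum_\psi|\tr(f\mid L^2_\psi)|\gg_\eps|\fn|^{r(\pi)+1-\eps}.
\]

\emph{Components.} By strong approximation, the adelic quotient of level $\fn_1\fn$ has $O_\eps(|\fn|^{1+\eps})$ orbits under $G_\infty$. By the choice of $S$, the corresponding lattices all contain $\Gamma(\fn_0\fn)$, for a fixed $\fn_0$ with support $S$. Each orbit thus contributes at most $m(\pi,\fn_0\fn)$, and the theorem follows.
\end{proof}

\section{Applications to Growth of Cohomology.}

\subsection{Betti Numbers}
Suppose that $G$ is anisotropic. Let $r_i$ be the maximum of $r(\pi)$ over the finitely many $\pi$ with $H^i(\fg,K;\pi)\neq0$. Matsushima's formula and Theorem \ref{main} give
\[
\dim H^i(\Gamma(\fn),\BC)\ll_\eps|\fn|^{r_i+\eps}
\]
for all $\fn$. The exponent $r_i$ is optimal under the hypotheses of Theorem \ref{main}(ii).

\begin{proof}[Proof of Corollary \ref{corball}]
By \cite{VZ}, a representation of $U(N-1,1)$ with cohomology in degree $i<N-1$ is attached to a Levi subgroup with noncompact factor $U(N-1-j,1)$ for some $j\leq i$, and $j=i$ occurs. Its types have the form $(N-j,\mu)$ with $\mu$ a partition of $j$, and $\mu=1^j$ is among them.

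This choice of $\mu$ maximizes $D$. It also maximizes $\sum m_d(m_d+1)$, since any other choice gives a partition with at most $j$ parts. So $r(\pi)=r(N-j,1^j)=Nj$, and $r_i=Ni$.
\end{proof}

\subsection{Comparison With the Sarnak--Xue Conjecture}
If $G_\infty$ is compact there is nothing to prove. Otherwise $[\Gamma(1):\Gamma(\fn)]=|\fn|^{N^2-1+o(1)}$ by strong approximation. Corollary \ref{corSX} then follows from Theorem \ref{main}(i) and the next inequality.

\begin{proposition}
If $\lambda$ is a type of $\pi$, then $r(\lambda)\leq(N^2-1)\cdot2/p(\pi)$.
\end{proposition}

\begin{proof}
Let $\pi_v$ be attached to $\prod U(a_i,b_i)$, with $a_i+b_i=\lambda_i$. By \cite[Theorem 6.16]{VZ}, the nonzero coordinates of its Langlands exponent are the first $\min(a_i,b_i)$ terms of the sequences $\lambda_i-1,\lambda_i-3,\dots$. The half-sum of the positive restricted roots is $(N-1,N-3,\dots)$, whose partial sums are $j(N-j)$. The usual bound for the matrix coefficients of a Langlands quotient, recalled in \cite[\S5.4]{GG}, gives $2/p(\pi)\geq1-\theta$, where
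\[
\theta=\max\frac{\sum_ij_i(\lambda_i-j_i)}{j(N-j)} .
\]
The maximum is over integers $0\leq j_i\leq\lambda_i/2$ with $j=\sum j_i>0$, and $\theta=0$ if $\lambda=1^N$. We must show that $r(\lambda)\leq(N^2-1)(1-\theta)$.

Let $d$ be the largest part of $\lambda$, and let $b$ be the number of parts greater than $1$. If $b=0$, then $r(\lambda)=N^2-1$. If $b=1$, then $\theta=(d-1)/(N-1)$, and the inequality reads $N(N-d)\leq(N+1)(N-d)$.

Suppose that $b\geq2$. Put $u_i=j_i/j$, $w_i=(\lambda_i-j_i)/(N-j)$, $\alpha=j/N$ and $\beta=1-\alpha$. Then
\[
u_iw_i\leq(\alpha u_i+\beta w_i)(\beta u_i+\alpha w_i)=\frac{\lambda_i}N(\beta u_i+\alpha w_i).
\]
Summing over $i$ gives $\theta\leq d/N$. It is thus enough to prove that $N^2-1-r(\lambda)\geq Nd$.

Remove one copy of $d$ from the parts greater than $1$. Let $s_1$ be the sum of the remaining ones, and $s_2$ the sum of their squares. Expanding the definition of $r(\lambda)$ gives
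\[
2\big(N^2-1-r(\lambda)-Nd\big)=2m_1s_1+s_1^2+s_2-\sum_{d'\geq2}m_{d'}(m_{d'}+1).
\]
Since $s_1\geq2(b-1)$ and $s_2\geq4(b-1)$, the right side is at least $4b(b-1)-b(b+1)$, which is positive.
\end{proof}

\begin{thebibliography}{AGIKMS}
\bibitem[AJ]{AJ} J. Adams and J. Johnson, \emph{Endoscopic groups and packets of non-tempered representations}, Compositio Math. 64 (1987).
\bibitem[AT]{AT} S. Andrews and N. Thiem, \emph{The combinatorics of $GL_n$ generalized Gelfand--Graev characters}, arXiv:1505.00763.
\bibitem[AMR]{AMR} N. Arancibia, C. M\oe glin and D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse 27 (2018).
\bibitem[Ar]{Ar} J. Arthur, \emph{The invariant trace formula II. Global theory}, J. Amer. Math. Soc. 1 (1988).
\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint (2024).
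\bibitem[BH]{BH} A. I. Badulescu and G. Henniart, \emph{Shintani relation for base change: unitary and elliptic representations}, Contemp. Math. 664 (2016).
\bibitem[BC]{BC} N. Bergeron and L. Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour la topologie des vari\'et\'es hyperboliques}, Invent. Math. 192 (2013).
\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[DGG]{DGG} R. Dalal and M. Gerbelli-Gauthier, \emph{Statistics of cohomological automorphic representations on unitary groups via the endoscopic classification}, arXiv:2212.12138.
\bibitem[DGM]{DGM} R. Dalal, M. Gerbelli-Gauthier and S. Marshall, \emph{Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $GL_N$}, arXiv:2511.11063.
\bibitem[DeB1]{DeB1} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
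\bibitem[DeB2]{DeB2} S. DeBacker, \emph{Parametrizing nilpotent orbits via Bruhat--Tits theory}, Ann. of Math. 156 (2002).
\bibitem[Fe]{Fe} A. Ferrari, \emph{Th\'eor\`eme de l'indice et formule des traces}, Manuscripta Math. 124 (2007).
\bibitem[Ge]{Ge} P. G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra 46 (1977).
\bibitem[GG]{GG} M. Gerbelli-Gauthier, \emph{Limit multiplicity for unitary groups and the stable trace formula}, arXiv:2105.09834.
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Ka77]{Ka77} N. Kawanaka, \emph{On the irreducible characters of the finite unitary groups}, J. Math. Soc. Japan 29 (1977).
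\bibitem[Ka85]{Ka85} N. Kawanaka, \emph{Generalized Gelfand--Graev representations and Ennola duality}, Adv. Stud. Pure Math. 6 (1985).
\bibitem[KM]{KM} J.-L. Kim and F. Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. 125 (2003).
\bibitem[Ko]{Ko} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).
\bibitem[Ma]{Ma} S. Marshall, \emph{Endoscopy and cohomology growth on $U(3)$}, Compositio Math. 150 (2014).
\bibitem[MS]{MS} S. Marshall and S. W. Shin, \emph{Endoscopy and cohomology of $U(n,1)$}, arXiv:1804.05047.
\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[MP]{MP} A. Moy and G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).
\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
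\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
\bibitem[Xu]{Xu} B. Xu, \emph{On M\oe glin's parametrization of Arthur packets for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Canad. J. Math. 69 (2017).
\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\end{thebibliography}

\end{document}
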